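# The hydrodynamic limit of the ∇φ interface model without convexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the hydrodynamic limit for the Langevin dynamics of gradient interface models with a general non-convex, finite-range interaction of $p$-growth, in every dimension and at every temperature. We assume neither uniqueness of gradient Gibbs measures nor strict convexity of the surface tension. This solves a problem posed by Deuschel, Nishikawa and Vignaud. We also prove the dynamical large deviation principle and treat the conservative dynamics. The proof uses the interpolation of partition functions and the Young–Gibbs measures of Kotecký and Luckhaus.

## 1. Introduction

### 1.1. Previous results

The ∇φ model has formal Hamiltonian $H=\sum_{x\sim y}V(\varphi(x)-\varphi(y))$ for $\varphi:\mathbb Z^d\to\mathbb R$. Under diffusive scaling, its Langevin dynamics is expected to converge to $\partial_th=\operatorname{div}\sigma'(\nabla h)$, where $\sigma$ is the surface tension. For $d=1$ the gradient field is the model of Guo, Papanicolaou and Varadhan [GPV]. For $d\ge2$, the best results known to us are the following.

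* For $0<c\le V''\le C$, the limit was proved by Funaki and Spohn [FS] on the torus and by Nishikawa [N2] with Dirichlet conditions. In the same class, Funaki and Nishikawa [FN] proved dynamical large deviations, Nishikawa [N1] treated the conservative dynamics, and Armstrong and Dario [AD] obtained a rate.
* Dario [D] proved the limit, with a rate, for degenerate convex potentials of superquadratic growth, on the torus and with smooth initial data.
* Deuschel, Nishikawa and Vignaud [DNV] treated non-convex potentials of quadratic growth. They *assume* that each tilt has a unique ergodic Gibbs measure and that $\sigma$ is $C^{1,1}$ and uniformly convex. These hypotheses are known in a high-temperature regime [CD, CDM].

Uniqueness is false in general. Biskup and Kotecký [BK] proved phase coexistence for
$$V(s)=-\log\big(qe^{-\kappa_1s^2/2}+(1-q)e^{-\kappa_2s^2/2}\big)$$
with suitable parameters. In [DNV, §2.3], the hydrodynamic limit in this situation is called a "very challenging open problem". The recent non-perturbative work of Buchholz, Cotar and Schweiger [BCS] concerns equilibrium fluctuations at zero tilt.

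### 1.2. Setting

Let $A\subset\mathbb Z^d\setminus\{0\}$ be finite and contain $e_1,\dots,e_d$. Put
$$D\varphi(x)=(\varphi(x+a)-\varphi(x))_{a\in A},\qquad \nabla\varphi(x)=(\varphi(x+e_i)-\varphi(x))_{i\le d}.$$
Our only assumption on the interaction $U\in C^2(\mathbb R^A)$ is that, for some $p\in(1,\infty)$ and $c,C>0$,
$$\min\{U(z),\,z\cdot U'(z)\}\ge c\sum_{i=1}^d|z_{e_i}|^p-C,\qquad |U'(z)|\le C(1+|z|^{p-1}).\tag{H}$$
Condition (H) is preserved under $U\mapsto\beta U$ for every $\beta>0$. It covers the potentials of [FS], [D], [DNV] and [BK]. It also covers every polynomial $V$ of even degree $\ge2$ with positive leading coefficient, such as $\beta(s^2-1)^2$. Adding a constant, we assume $U(z)\ge c\sum_i|z_{e_i}|^p$.

For finite $\Lambda$, let $\Lambda^+=\Lambda-(A\cup\{0\})$ and
$$H_\Lambda(\varphi)=\sum_{x\in\Lambda^+}U(D\varphi(x)),\qquad F_\Lambda(\psi)=-\log\int_{\varphi=\psi\text{ off }\Lambda}e^{-H_\Lambda(\varphi)}\prod_{x\in\Lambda}d\varphi(x).$$
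Let $\gamma_\Lambda^\psi$ be the corresponding probability measure, and write $\partial_xH=\partial H_{\{x\}}/\partial\varphi(x)$. Put $Q_L=[-L,L]^d\cap\mathbb Z^d$, $\ell_u(x)=u\cdot x$ and $\hat u=(u\cdot a)_{a\in A}$. The surface tension is
$$\sigma(u)=\lim_{L\to\infty}\sigma_L(u),\qquad\sigma_L(u)=F_{Q_L}(\ell_u)/|Q_L|.$$

The *cell* of $x$ is $x/N+[-\frac1{2N},\frac1{2N})^d$. For a function $g$ on the continuum, $g^N$ denotes the step function of its cell averages, and $g_N(x)=Ng^N(x/N)$. We treat two boundary conditions together.

* **Periodic.** Here $O=\mathbb T^d$, $O_N=(\mathbb Z/N\mathbb Z)^d$ and $f=0$. The spaces $C_c^\infty(O)$ and $W_0^{1,p}(O)$ mean $C^\infty(\mathbb T^d)$ and $W^{1,p}(\mathbb T^d)$.
* **Dirichlet.** Here $O\subset\mathbb R^d$ is a bounded Lipschitz domain, $f\in C_c^1(\mathbb R^d)$, and $O_N=\{x:x/N+[-\frac5{2N},\frac5{2N})^d\subset O\}$, as in [DNV]. Off $O_N$, heights are frozen at $f_N$.

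In macroscopic time, the dynamics is
$$d\varphi_t(x)=-N^2\partial_xH(\varphi_t)\,dt+\sqrt2\,N\,dB_t(x),\qquad x\in O_N,\tag{1.1}$$
with independent Brownian motions $B(x)$. The profile $h_t^N$ equals $\varphi_t(x)/N$ on the cell of $x$. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2=L^2(O)$, and fix $T<\infty$.

For $h_0\in L^2$ and $v\in L^2(0,T;L^2)$, let $S(v)$ be the unique solution, in the sense of Section 4, of
$$\partial_th=\operatorname{div}\sigma'(\nabla h)+v,\qquad h_t-f\in W_0^{1,p}(O),\qquad h|_{t=0}=h_0.\tag{1.2}$$

### 1.3. Results

All four theorems assume (H).

**Theorem A (hydrodynamic limit).** *Let $h_0\in L^2$. Suppose $\varphi_0$ is independent of $B$ and $\mathbb E\|h_0^N-h_0\|^2\to0$. Then*
$$\mathbb E\sup_{t\le T}\|h_t^N-S(0)_t\|^2\to0.$$

**Theorem B (large deviations).** *Let $p>2d/(d+2)$, which includes every $p\ge2$. Suppose the initial data are deterministic and $h_0^N\to h_0$ in $L^2$. Then $h^N$ satisfies the large deviation principle in $C([0,T];L^2)$ with speed $N^d$ and good rate function*
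$$I(h)=\frac14\int_0^T\|\partial_th-\operatorname{div}\sigma'(\nabla h)\|^2\,dt$$
*for $h$ in the range of $S$, and $I(h)=\infty$ otherwise.*

For the conservative dynamics, take the periodic case and let $\mathsf L_N=-N^2\Delta$, where $\Delta$ is the lattice Laplacian. Consider
$$d\varphi_t=-N^2\mathsf L_N\,\partial H(\varphi_t)\,dt+\sqrt2\,N\,\mathsf L_N^{1/2}dB_t,\qquad\partial H=(\partial_xH)_x.\tag{1.3}$$
The mean height is conserved, and we normalise it to zero.

**Theorem C (conservative dynamics).** *Suppose the initial data for (1.3) are deterministic and $h_0^N\to h_0$ in $L^2$. Then $h^N$ converges in probability in $C([0,T];\dot H^{-1}(\mathbb T^d))$ to the $\dot H^{-1}$ gradient flow of $\int\sigma(\nabla h)$ from $h_0$, that is, to the solution of $\partial_th=-\Delta\operatorname{div}\sigma'(\nabla h)$.*

The input from equilibrium is as follows. Let $\Omega=\mathbb R^{\mathbb Z^d}/\mathbb R$, with shifts $\tau_x\varphi=\varphi(x+\cdot)$. A probability measure $\mu$ on $\Omega$ is *Gibbs* if $\mu=\int\gamma_\Lambda^\psi\,\mu(d\psi)$ for all finite $\Lambda$. Let $\mathcal G$ be the set of shift-invariant Gibbs measures with $\mu[|\nabla\varphi(0)|^p]<\infty$. The *tilt* is $u_\mu=\mu[\nabla\varphi(0)]$. On $\Omega$ we write $z=D\varphi(0)$.

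**Theorem D (thermodynamics).**

*(a) The function $\sigma$ exists, is convex and $C^1$, and satisfies $c|u|^p-C\le\sigma(u)\le C(1+|u|^p)$.*

*(b) Every ergodic $\nu\in\mathcal G$ with tilt $u$ satisfies*
$$\nu[\hat w\cdot U'(z)]=w\cdot\sigma'(u)\quad(w\in\mathbb R^d),\qquad\nu[z\cdot U'(z)]=1+u\cdot\sigma'(u).$$

*(c) The function $\sigma-\sigma(0)$ equals the surface tension defined through tori in [FS, DNV, D].*

Existence and convexity of $\sigma$ are due to Kotecký and Luckhaus [KL] under slightly different hypotheses; see also Sheffield [S]. The identities in (b) were proved in [FS] and [DNV] under their respective assumptions. Our results are qualitative: unlike [AD, D], they give no rate.

### 1.4. Method

The static theory of [KL] rests on interpolating between boundary conditions in a thin layer, at negligible cost in free energy. We interpolate between an affine boundary condition and a sample from an arbitrary ergodic state. This shows that all coexisting phases with a given tilt carry the same stress.

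We then describe the dynamics by a space-time version of the Young–Gibbs measure of [KL]. This measure never has to be identified. In the $L^2$ method of [FS], it enters only through inequality (3.2), which holds for every mixture of phases.

## 2. Partition functions

Let $r$ be the $\ell^\infty$-diameter of $A\cup\{0\}$, let $p'=p/(p-1)$, and put
$$E_\Lambda(\varphi)=\sum_{x\in\Lambda}(1+|D\varphi(x)|^p).$$
The quantity $F_\Lambda(\psi)$ depends only on $\psi$ at sites outside $\Lambda$ within distance $r$ of $\Lambda$. It is unchanged when a constant is added to $\psi$.

Writing each increment as a sum along a lattice path gives $\sum|D\xi|^p\le C\sum|\nabla\xi|^p$ for finitely supported $\xi$, and also on the torus. Hence
$$E_{\Lambda^+}(\varphi)\le CE_{\Lambda^+}(\psi)+C\sum_{x\in\Lambda^+}|\nabla\varphi(x)|^p\qquad\text{if }\varphi=\psi\text{ off }\Lambda.\tag{2.1}$$

We use the Gibbs variational principle: $F_\Lambda(\psi)\le\int\rho\,(H_\Lambda+\log\rho)$ for probability densities $\rho$ on $\mathbb R^\Lambda$, with equality for $\gamma_\Lambda^\psi$.

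**Lemma 1.** *We have $|F_\Lambda(\psi)|+\gamma_\Lambda^\psi[E_{\Lambda^+}]\le CE_{\Lambda^+}(\psi)$. For $w\in\mathbb R^d$,*
$$F_\Lambda(\psi+\ell_w)\le F_\Lambda(\psi)+\sum_{x\in\Lambda^+}\gamma_\Lambda^\psi\big[U(D\varphi(x)+\hat w)-U(D\varphi(x))\big].\tag{2.2}$$

*Proof.* Taking $\rho$ uniform on $\psi+[0,1]^\Lambda$ gives $F_\Lambda(\psi)\le CE_{\Lambda^+}(\psi)$. The change of variables $\varphi|_\Lambda\mapsto(\nabla_1\varphi(x))_{x\in\Lambda}$ is triangular with determinant $\pm1$. Therefore
$$\int e^{-H_\Lambda/2}\le e^{C|\Lambda|}.\tag{2.3}$$
Since $H_\Lambda\ge0$, this gives $F_\Lambda\ge-C|\Lambda|$. By Jensen's inequality,
$$\tfrac12\gamma_\Lambda^\psi[H_\Lambda]\le\log\gamma_\Lambda^\psi[e^{H_\Lambda/2}]\le F_\Lambda(\psi)+C|\Lambda|,$$
and (2.1) yields the moment bound. For (2.2), use the law of $\varphi+\ell_w$ under $\gamma_\Lambda^\psi$ as trial density. ∎

**Lemma 2 (gluing).** *Let $\Lambda_1,\dots,\Lambda_n\subset\Lambda$, with the sets $\Lambda_j^+$ pairwise disjoint. Put $\Gamma=\Lambda\setminus\bigcup_j\Lambda_j$. Then*
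$$F_\Lambda(\psi)\le\sum_jF_{\Lambda_j}(\psi)+C\,E_{\Gamma^+}(\psi)^{1/p}E_{\Lambda^+}(\psi)^{1/p'}.$$

*Proof.* Sample $\varphi^0$ independently from $\gamma_{\Lambda_j}^\psi$ on each $\Lambda_j$, and set $\varphi^0=\psi$ elsewhere. Let $\xi$ be independent of $\varphi^0$, uniform on $[0,1]^\Gamma$, and zero off $\Gamma$. Let $\rho$ be the density of $\varphi^0+\xi$ on $\mathbb R^\Lambda$. Entropy is additive and $\xi$ has entropy zero, so
$$\mathbb EH_\Lambda(\varphi^0)+\int\rho\log\rho=\sum_jF_{\Lambda_j}(\psi)+\sum_{x\in\Lambda^+\setminus\bigcup_j\Lambda_j^+}U(D\psi(x)).$$
The last sum is at most $CE_{\Gamma^+}(\psi)$. By (H) and Hölder's inequality,
$$H_\Lambda(\varphi^0+\xi)-H_\Lambda(\varphi^0)\le C\sum_{x\in\Gamma^+}(1+|D\varphi^0(x)|^{p-1})\le C|\Gamma^+|^{1/p}E_{\Lambda^+}(\varphi^0)^{1/p'}.$$
Lemma 1 gives $\mathbb E\,E_{\Lambda^+}(\varphi^0)\le CE_{\Lambda^+}(\psi)$. The claim follows because $|\Gamma^+|\le E_{\Gamma^+}(\psi)\le E_{\Lambda^+}(\psi)$. ∎

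**Proof of Theorem D(a).** Let $g:\mathbb R^d\to\mathbb R$ be Lipschitz, and affine on each of finitely many polytopes $P$ that partition $[-1,1]^d$. Apply Lemma 2 with $\Lambda=Q_{L'}$ and $\psi=L'g(\cdot/L')$. As the $\Lambda_j$, take the cubes $y+Q_L$ with $y\in(2L+2r+1)\mathbb Z^d$ and $y+Q_{L+r}\subset L'P$ for some $P$. As $L'\to\infty$, they fill a fraction $1-O(1/L)$ of each $L'P$. Hence
$$\limsup_{L'\to\infty}\frac{F_{Q_{L'}}(L'g(\cdot/L'))}{|Q_{L'}|}\le2^{-d}\int_{[-1,1]^d}\sigma_L(\nabla g)+C_gL^{-1/p}.\tag{2.4}$$

*Existence and growth.* With $g=\ell_u$, (2.4) gives $\limsup\sigma_L(u)\le\liminf\sigma_L(u)$. So $\sigma$ exists, and Lemma 1 gives its upper bound. If $\varphi=\ell_u$ off $\Lambda$, then $\nabla\varphi$ has average $u$ over $\Lambda^+$, so $H_\Lambda\ge c|\Lambda||u|^p$. Together with (2.3), this gives the lower bound.

*Convexity.* Let $u=\lambda u_1+(1-\lambda)u_2$ with $0<\lambda<1$ and $u_1\ne u_2$. Let $s\ge0$ be the $1$-periodic sawtooth with $s(0)=0$, slope $1-\lambda$ on $(0,\lambda)$, and slope $-\lambda$ on $(\lambda,1)$. Put
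$$g_k(\theta)=u\cdot\theta+\min\big\{k^{-1}s(k(u_1-u_2)\cdot\theta),\ (1-|\theta|_\infty)_+\big\}.$$
Since $g_k=\ell_u$ outside the cube, (2.4) gives $\sigma(u)\le2^{-d}\int\sigma(\nabla g_k)$. The gradients are bounded uniformly in $k$. Outside a set of measure $O(1/k)$ they equal $u_1$ or $u_2$, in asymptotic proportions $\lambda$ and $1-\lambda$. Letting $k\to\infty$ proves convexity.

*Differentiability.* For $|w|\le1$ and $K\ge1$, considering $|z|\le K$ and $|z|>K$ separately gives
$$U(z+\hat w)+U(z-\hat w)-2U(z)\le C_K|w|^2+CK^{-1}|w||z|^p.$$
Add (2.2) for $w$ and $-w$, with $\psi=\ell_u$, and use Lemma 1. This yields
$$\sigma(u+w)+\sigma(u-w)-2\sigma(u)\le C_K|w|^2+C_uK^{-1}|w|.$$
The left side is thus $o(|w|)$, so the subdifferential at $u$ is a single point. A differentiable convex function is $C^1$. ∎

The next lemma is the form of the Kotecký–Luckhaus interpolation that we need.

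**Lemma 3 (interpolation).** *Let $\nu$ be a shift-invariant ergodic measure on $\Omega$, not necessarily Gibbs, with $\nu[|z|^p]<\infty$ and tilt $u$. Put $\zeta(x)=\varphi(x)-\varphi(0)-u\cdot x$. Then*
$$\max_{x\in Q_L}\|\zeta(x)\|_{L^p(\nu)}=o(L),\tag{2.5}$$
*and $\nu[F_{Q_L}]/|Q_L|\to\sigma(u)$.*

*Proof.* By the $L^p$ ergodic theorem, $\zeta(ne_i)/n$ converges in $L^p(\nu)$. For fixed $y$, stationarity shows that $\zeta(ne_i)\circ\tau_y-\zeta(ne_i)$ is bounded in $L^p(\nu)$ uniformly in $n$. The limit is therefore invariant under all shifts, and equals its mean $0$. Joining $0$ to $x$ by $d$ axis-parallel segments proves (2.5).

Fix $\delta\in(0,1)$, and take large $L<L'$ with $\delta L/2\le L'-L\le\delta L$. Choose $\chi:\mathbb Z^d\to[0,1]$ equal to $1$ on $Q_{L+r}$, equal to $0$ off $Q_{L'}$, and with Lipschitz constant at most $C/(\delta L)$. Put
$$\psi_1=\ell_u+\chi\zeta,\qquad\psi_2=\ell_u+(1-\chi)\zeta.$$
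We have
$$D(\chi\zeta)(x)_a=\chi(x)D\zeta(x)_a+(\chi(x+a)-\chi(x))\,\zeta(x+a).\tag{2.6}$$
By (2.5), once $L$ is large depending on $\delta$, we have $\nu[|D\psi_i(x)|^p]\le C_\nu$ for all $x$, with $C_\nu$ independent of $\delta$.

Apply Lemma 2 to $Q_L\subset Q_{L'}$ with $\psi_1$ and with $\psi_2$, and take expectations. Since $|\Gamma^+|\le C\delta L^d$, Hölder's inequality gives
$$F_{Q_{L'}}(\ell_u)\le\nu[F_{Q_L}]+C_\nu\delta^{1/p}L^d,\qquad\nu[F_{Q_{L'}}]\le F_{Q_L}(\ell_u)+C_\nu\delta^{1/p}L^d.$$
Divide by the volume, let $L,L'\to\infty$, and then let $\delta\to0$. ∎

## 3. Gibbs measures

**Proof of Theorem D(b).** Integrate (2.2), with $\Lambda=Q_L$, against $\nu(d\psi)$, and use the Gibbs property. Lemma 3 applies both to $\nu$ and to the law of $\varphi+\ell_w$ under $\nu$. We obtain
$$\sigma(u+w)-\sigma(u)\le\nu[U(z+\hat w)-U(z)]\qquad(w\in\mathbb R^d).$$
Both sides vanish and are differentiable at $w=0$. Their gradients there must agree, which is the first identity.

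For $x\ne0$, integration by parts in $\varphi(x)$ under $\gamma_{\{x\}}^\psi$ gives $\nu[\zeta(x)\partial_xH]=1$. The integrand is integrable by (H) and Hölder's inequality. Take $\chi(x)=\chi_0(x/L)$, where $\chi_0\in C_c^\infty((0,1)^d)$ has integral $1$. Then
$$\sum_x\chi(x)=\sum_x\nu[\chi(x)\zeta(x)\partial_xH]=\sum_y\nu\big[D(\chi\zeta)(y)\cdot U'(D\varphi(y))\big].$$
By (2.5) and (2.6), the right side equals $\nu[(z-\hat u)\cdot U'(z)]\sum_y\chi(y)+o(L^d)$. Hence $\nu[(z-\hat u)\cdot U'(z)]=1$, which gives the second identity. ∎

Every $\mu\in\mathcal G$ has an ergodic decomposition $\mu=\int\nu\,P_\mu(d\nu)$ with $\nu\in\mathcal G$ almost surely; see [G, Ch. 14] and [S, Ch. 3]. The components are Gibbs because each shift-invariant event agrees $\mu$-a.s. with an event unaffected by changing finitely many heights. Theorem D(b) therefore gives
$$\mu[(z-\hat w)\cdot U'(z)]-1=\int(u_\nu-w)\cdot\sigma'(u_\nu)\,P_\mu(d\nu).\tag{3.1}$$
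By convexity, the integrand is at least $\sigma(u_\nu)-\sigma(w)$. Jensen's inequality now yields the central inequality
$$\boxed{\ \mu[(z-\hat w)\cdot U'(z)]-1\ \ge\ \sigma(u_\mu)-\sigma(w)\qquad(\mu\in\mathcal G,\ w\in\mathbb R^d).\ }\tag{3.2}$$

We also need a criterion for the Gibbs property. Let $\mathcal T$ be the union of the spaces $C_c^1(\mathbb R^\Lambda/\mathbb R)$ over finite $\Lambda\supset Q_r$, viewed as functions on $\Omega$. For $G\in\mathcal T$, the function
$$G^*=\partial_0G-G\,\partial_0H$$
is bounded and continuous. By separability, there is a countable $\mathcal T_0\subset\mathcal T$ such that each $G^*$ is a uniform limit of functions $G_n^*$ with $G_n\in\mathcal T_0$.

**Lemma 4.** *If $\mu$ is shift-invariant and $\mu[G^*]=0$ for all $G\in\mathcal T_0$, then $\mu$ is Gibbs.*

*Proof.* Fix a finite $\Lambda$, and take $Q_k\supset\Lambda+Q_r$. By shift invariance, $\mu[\partial_xG-G\partial_xH]=0$ for $x\in\Lambda$ and $G\in C_c^1(\mathbb R^{Q_k}/\mathbb R)$. Replacing $G$ by $e^{H_\Lambda}G$ gives $\mu[e^{H_\Lambda}\partial_xG]=0$.

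Pin one height in $Q_k\setminus\Lambda$. The marginal of $\mu$ on $Q_k$, multiplied by $e^{H_\Lambda}$, is a Radon measure whose distributional derivatives in the variables $\varphi(x)$, $x\in\Lambda$, vanish. It is therefore the product of Lebesgue measure in these variables with a measure in the others. So the conditional law on $\Lambda$, given the heights on $Q_k\setminus\Lambda$, is $\gamma_\Lambda^\varphi$. Since $k$ is arbitrarily large, $\mu$ is Gibbs. ∎

**Proof of Theorem D(c).** Let
$$\sigma_N^{\rm per}(u)=-N^{-d}\log\int\exp\Big(-\sum_xU(D\varphi(x)+\hat u)\Big)d\varphi,$$
where the integral is over mean-zero functions on the discrete torus. We must show that $\sigma_N^{\rm per}(u)-\sigma_N^{\rm per}(0)\to\sigma(u)-\sigma(0)$.

Let $\mu_N$ be the corresponding law of $\varphi+\ell_u$ on $\Omega$. Integration by parts gives $\mu_N[(z-\hat u)\cdot U'(z)]=1-N^{-d}$, and $\mu_N[G^*]=0$ for large $N$. By (H), $\mu_N[|z|^p]\le C(1+|u|^p)$. Thus $(\mu_N)$ is tight. Every limit point $\mu$ belongs to $\mathcal G$, has tilt $u$, and satisfies $\mu[(z-\hat u)\cdot U'(z)]\le1$ by Fatou's lemma.

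By (3.1) and Jensen's inequality,
$$\int\big[\sigma(u)-\sigma(u_\nu)-(u-u_\nu)\cdot\sigma'(u_\nu)\big]P_\mu(d\nu)\le0.$$
The integrand is nonnegative, so almost surely the tangent plane at $u_\nu$ also touches $\sigma$ at $u$. This means $\sigma'(u_\nu)=\sigma'(u)$. Part (b) and uniform integrability give
$$w\cdot(\sigma_N^{\rm per})'(u)=\mu_N[\hat w\cdot U'(z)]\to w\cdot\sigma'(u).$$
Integrate along the segment from $0$ to $u$, using dominated convergence. ∎

## 4. The limit equation

Let $\mathcal V=W_0^{1,p}(O)\cap L^2$. Define $J(h)=\int_O\sigma(\nabla h)$ for $h\in f+\mathcal V$, and $J=\infty$ elsewhere on $L^2$. By Theorem D(a), $J$ is convex, lower semicontinuous and densely defined. Convexity and the growth bounds give $|\sigma'(u)|\le C(1+|u|^{p-1})$. The space $C_c^\infty(O)$ is dense in $\mathcal V$, by truncation and approximation. It follows that $\xi\in\partial J(h)$ if and only if $h\in f+\mathcal V$ and $\xi=-\operatorname{div}\sigma'(\nabla h)\in L^2$.

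We use the following theorem of Brezis [B, Theorems 3.4 and 3.6], valid for any such functional on a Hilbert space.

> For $h_0\in L^2$ and $v\in L^2(0,T;L^2)$, there is a unique $h\in C([0,T];L^2)\cap H^1_{\rm loc}((0,T];L^2)$ starting at $h_0$ with $v-\partial_th\in\partial J(h)$ for a.e. $t$. The distance between two solutions with the same $v$ is non-increasing. If $J(h_0)<\infty$, then $h\in H^1(0,T;L^2)$ and $J(h_t)$ is bounded.

This solution is $S(v)$.

**Lemma 5 (compactness).** *Let $y_n\in C([0,T];L^2)$, and let $\mathcal E_n:[0,T]\to[0,\infty]$ be measurable. Assume:*

1. *$\sup_t\|y_n(t)\|+\int_0^T\mathcal E_n$ is bounded in $n$.*
2. *For each $k$ in a dense subset of $L^2$, there is a modulus of continuity $\omega_k$ with $|\langle y_n(t)-y_n(s),k\rangle|\le\omega_k(|t-s|)+o(1)$, uniformly in $s,t$.*
3. *For each $t$, the sequence $y_n(t)$ is precompact in $L^2$ along any subsequence on which $\mathcal E_n(t)$ is bounded.*

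*Then $(y_n)$ is precompact in $L^2(0,T;L^2)$.*

*Proof.* By 1, 2 and the Arzelà–Ascoli argument, every subsequence has a further subsequence with $y_n(t)\rightharpoonup y(t)$ for all $t$. By 3, $\|y_n(t)-y(t)\|\mathbf 1_{\{\mathcal E_n(t)\le K\}}\to0$ for all $t$ and $K$. The set $\{\mathcal E_n>K\}$ has measure at most $C/K$. Apply bounded convergence, and let $K\to\infty$. ∎

**Lemma 6.** *If $p>2d/(d+2)$ and $v_n\rightharpoonup v$ in $L^2(0,T;L^2)$, then $S(v_n)\to S(v)$ in $C([0,T];L^2)$.*

*Proof.* Put $y_n=S(v_n)$ and $\mathcal E_n=\|\nabla y_n\|_{L^p}^p$. The inequality
$$\tfrac12\tfrac d{dt}\|y_n-f\|^2+J(y_n)\le J(f)+\langle v_n,y_n-f\rangle$$
gives condition 1 of Lemma 5. Testing (1.2) against $k\in C_c^\infty(O)$ gives condition 2, with $\omega_k(\delta)=C_k(\delta^{1/2}+\delta^{1/p})$. Condition 3 is Rellich's theorem. By monotonicity of $\partial J$,
$$\tfrac12\|y_n(t)-S(v)_t\|^2\le\int_0^t\langle v_n-v,y_n-S(v)\rangle\,ds.$$
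The functions $\mathbf 1_{[0,t]}(y_n-S(v))$, for all $n$ and $t$, form a precompact set. Hence the right side tends to zero uniformly in $t$. ∎

## 5. Estimates for the dynamics

To prove Theorems A and B together, we add a control:
$$d\varphi_t(x)=\big[-N^2\partial_xH(\varphi_t)+Nv_t^N(x)\big]dt+\sqrt2\,N\,dB_t(x),\qquad x\in O_N.\tag{5.1}$$
The process $v^N$ is progressively measurable. We identify it with a step function that vanishes off the cells of $O_N$. In Sections 5 and 6 we assume that the initial data are deterministic, that $h_0^N\to h_0$ in $L^2$, and that
$$\int_0^T\|v_t^N\|^2dt\le m\quad\text{a.s.}$$
for a fixed $m$.

Fix a countable $\mathbb Q$-vector space $\mathcal K\subset C_c^\infty(O)$ that is dense in $\mathcal V$. Let $\mathcal D$ be the countable set of functions $g_t=f+\sum_{j=0}^nt^jk_j$ with $k_j\in\mathcal K$. Define
$$\mathcal A_N(t,g)=N^{-d}\sum_{x\in O_N^+}\big(D\varphi_t(x)-D(g_t)_N(x)\big)\cdot U'(D\varphi_t(x))-N^{-d}|O_N|.$$
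For $g\in\mathcal D$ and large $N$, the function $\varphi_t-(g_t)_N$ vanishes off $O_N$. Itô's formula gives
$$\begin{aligned}\tfrac12\|h_t^N-g_t^N\|^2={}&\tfrac12\|h_0^N-g_0^N\|^2+\int_0^t\langle v_s^N-\partial_sg_s,\,h_s^N-g_s^N\rangle\,ds\\&-\int_0^t\mathcal A_N(s,g)\,ds+M_t^{N,g},\end{aligned}\tag{5.2}$$
where the local martingale $M^{N,g}$ has quadratic variation $2N^{-d}\int_0^t\|h_s^N-g_s^N\|^2ds$.

Put $Y_t=\|h_t^N-f^N\|^2$, $Y^*=\sup_{t\le T}Y_t$ and $\mathcal E_N(t)=N^{-d}E_{O_N^+}(\varphi_t)$.

**Lemma 7.** *The solution of (5.1) does not explode. For every $q\ge1$ and $g\in\mathcal D$,*
$$Y^*+\int_0^T\mathcal E_N\le C\big(1+Y_0+\sup_t|M_t^{N,f}|\big),\tag{5.3}$$
$$\mathbb E(Y^*)^q\le C_q(1+Y_0)^q,\qquad\mathbb E\sup_t|M_t^{N,g}|^2\le C_g(1+Y_0)N^{-d}.\tag{5.4}$$

*Proof.* By (H), (2.1) and Young's inequality, $\mathcal A_N(t,f)\ge c\,\mathcal E_N(t)-C$. For $g=f$, the control term in (5.2) is at most $\sqrt{mTY^*}\le Y^*/4+mT$. This gives (5.3) up to the exit time from any ball.

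For the stopped process, the Burkholder–Davis–Gundy inequality gives
$$\mathbb E(Y^*)^q\le C_q(1+Y_0)^q+C_q\mathbb E(Y^*)^{q/2}.$$
Absorb the last term and let the radius tend to infinity. This proves non-explosion and the first bound in (5.4). The second follows from Doob's inequality. ∎

The next lemma uses the entropy and Feynman–Kac method of [GPV, KOV]. No entropy bound is needed at time zero, because the noise supplies one.

**Lemma 8 (local equilibrium).** *Let $0<t_1<t_2\le T$, $\alpha\in C_c(O)$ and $G\in\mathcal T$. Put*
$$W(\varphi)=\sum_x\alpha(x/N)\,G^*(\tau_x\varphi),\qquad X_N=N^{-d}\int_{t_1}^{t_2}W(\varphi_t)\,dt.$$
*Then $\mathbb E|X_N|=O(N^{-1}\log N)$.*

*Proof.* In the Dirichlet case, the state space is $\mathbb R^{O_N}$. In the periodic case, project (5.1) onto the mean-zero functions; this changes neither $H$ nor $W$. Let $\pi=Z^{-1}e^{-H_{O_N}}d\varphi$ on the state space. Then $\log Z\le CN^d$, by (2.3) or, on the torus, by integrating along a spanning tree. Let $\mathbb P_\pi$ be the law of the stationary uncontrolled process.

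We use a standard consequence of Girsanov's theorem. Suppose $d\xi=\beta\,dt+\sqrt2N\,dB$ with $\beta$ adapted. Compare it with a non-explosive diffusion having the same initial law, the same noise coefficient, and locally Lipschitz drift $\beta_0$. The relative entropy of the first path law with respect to the second is at most
$$(4N^2)^{-1}\,\mathbb E\int|\beta-\beta_0(\xi)|^2dt.\tag{5.5}$$

*Step 1: entropy.* By Lemma 7, there is $s=s_N\in[t_1/2,t_1]$ with $\mathbb EH_{O_N}(\varphi_s)\le CN^d$. Also $|\varphi_t(x)-f_N(x)|\le N^{1+d/2}\sqrt{Y^*}$. So for some constant $K>0$ and all large $N$,
$$\sup_t\mathbb E|\partial H(\varphi_t)|^2\le N^K.$$

Let $\varepsilon=N^{-K-2}$, and let $\rho$ be the law of $\varphi_s$. Let $\tilde\rho$ be the law of $\varphi_{s-\varepsilon}$ convolved with the centred Gaussian of covariance $2N^2\varepsilon\,\mathrm{Id}$. Applying (5.5) on $[s-\varepsilon,s]$ with $\beta_0=0$ gives $\operatorname{Ent}(\rho|\tilde\rho)\le CN^d$. The density of $\tilde\rho$ is at most $\exp(CN^d\log N)$. Hence
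$$\operatorname{Ent}(\rho|\pi)\le\operatorname{Ent}(\rho|\tilde\rho)+CN^d\log N+\mathbb EH_{O_N}(\varphi_s)+\log Z\le CN^d\log N.$$

Now apply (5.5) on $[s,T]$ with $\beta_0=-N^2\partial H$, and use the chain rule for entropy. The law of $(\varphi_t)_{s\le t\le T}$ has relative entropy at most $CN^d\log N$ with respect to $\mathbb P_\pi$.

*Step 2: an exponential moment.* Put $b_x=\alpha(x/N)\,G\circ\tau_x$. For large $N$, the vector $b$ is supported in $O_N$, and $|b|^2\le CN^d$. Let $k$ be smooth and compactly supported on the state space. In the periodic case, extend it to be invariant under adding constants. Integration by parts gives $\pi[Wk^2]=-2\pi[k\,b\cdot\partial k]$, so
$$\pm N\pi[Wk^2]-N^2\pi[|\partial k|^2]\le CN^d\,\pi[k^2].$$
The uncontrolled process is reversible, with Dirichlet form the closure of $N^2\pi[|\partial k|^2]$. Since $W$ is bounded, the Feynman–Kac formula and the spectral theorem give
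$$\mathbb E_\pi\exp(\pm N^{d+1}X_N)\le e^{CN^d}.$$
The entropy inequality and Step 1 now give $N^{d+1}\mathbb E|X_N|\le CN^d\log N$. ∎

## 6. Convergence

**Proposition 9.** *Assume that $v^N\equiv0$ or that $p>2d/(d+2)$. Then*
$$\sup_{t\le T}\|h_t^N-S(v^N)_t\|\to0\quad\text{in probability}.$$

*Proof.* **Step 1: reduction to a fixed sample.** By Lemmas 7 and 8, every subsequence has a further subsequence along which, almost surely:

* $\sup_t|M_t^{N,g}|\to0$ for every $g\in\mathcal D$;
* $X_N\to0$ for all rational $t_1,t_2$, all $G\in\mathcal T_0$, and all $\alpha$ in a fixed countable uniformly dense subset of $C_c(O)$.

Fix such a sample. It suffices to prove convergence for it, and the rest of the argument is deterministic. By (5.3),
$$\sup_N\Big(\sup_t\|h_t^N\|+\int_0^T\mathcal E_N\Big)<\infty.\tag{6.1}$$

Suppose convergence fails. Along a subsequence, there are times $t_N\to t$ with
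$$\inf_N\|h_{t_N}^N-S(v^N)_{t_N}\|>0.$$
We may assume that $v^N\rightharpoonup v$ and $h^N\rightharpoonup h$ in $L^2(0,T;L^2)$. Then $S(v^N)_{t_N}\to S(v)_t$, by Lemma 6 or trivially if $v^N\equiv0$. We obtain a contradiction by proving $h_{t_N}^N\to S(v)_t$.

**Step 2: the weak limit.** In the Dirichlet case, extend $h^N-f^N$ by zero. Its difference quotients with step $1/N$ are bounded in space-time $L^p$, by (6.1). So the zero extension of $h-f$ has a gradient in $L^p$. Since $O$ is Lipschitz,
$$h-f\in L^p(0,T;\mathcal V).$$
The same conclusion holds on the torus.

If $p>2d/(d+2)$, then $h^N\to h$ strongly in $L^2(0,T;L^2)$. To see this, we check the conditions of Lemma 5. Condition 1 is (6.1). For condition 2, subtract (5.2) for $g=f+k$ from (5.2) for $g=f$, with $k\in\mathcal K$. By (H) and (6.1),
$$|\langle h_{s'}^N-h_s^N,k\rangle|\le C_k\big(|s'-s|^{1/2}+|s'-s|^{1/p}\big)+o(1).$$

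For condition 3, suppose $\mathcal E_N(s)$ is bounded. The multilinear interpolants of $h_s^N-f^N$ are then bounded in $W^{1,p}$. They are therefore precompact in $L^1$ and bounded in $L^q$ for some $q>2$. The step functions have comparable $L^q$ norms and differ from the interpolants by $O(1/N)$ in $L^p$. Hence they are precompact in $L^2$.

In both cases of the proposition, we conclude that for $g\in\mathcal D$,
$$\int_0^{t_N}\langle v^N-\partial_sg,\,h^N-g^N\rangle\,ds\to\int_0^t\langle v-\partial_sg,\,h-g\rangle\,ds.\tag{6.2}$$

**Step 3: the Young–Gibbs measure.** Consider the measures
$$R_N=\int_0^TN^{-d}\sum_{x\in O_N^+}\delta_{(s,\,x/N,\,\tau_x\varphi_s)}\,ds,$$
with configurations extended periodically in the periodic case. By (6.1), $\int|\varphi(y)-\varphi(0)|^p\,dR_N$ is bounded for each $y$. So $(R_N)$ is tight, and along a subsequence
$$R_N\to R=ds\,d\theta\,\mu_{s,\theta}(d\varphi)$$
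weakly, where $(s,\theta)\in[0,T]\times O$ and each $\mu_{s,\theta}$ is a probability measure on $\Omega$.

We claim that, for almost every $(s,\theta)$,
$$\mu_{s,\theta}\in\mathcal G,\qquad u_{\mu_{s,\theta}}=\nabla h_s(\theta).\tag{6.3}$$

The $p$-th moment is finite by Fatou's lemma. Let $\eta\in C_c^\infty((0,T)\times O)$, and let $\Psi$ be bounded and continuous on $\Omega$. Shifting the summation index gives $\int\eta\,(\Psi\circ\tau_y-\Psi)\,dR_N\to0$. This proves shift invariance.

Next, $X_N\to0$ gives
$$\int_{t_1}^{t_2}\!\!\int_O\alpha(\theta)\,\mu_{s,\theta}[G^*]\,d\theta\,ds=0$$
for the countable family in Step 1. Lemma 4 yields the Gibbs property.

Finally, $\nabla\varphi(0)$ is uniformly integrable under $R_N$, since $p>1$. Summation by parts then gives $\int\eta\,\nabla_i\varphi(0)\,dR=-\iint h\,\partial_i\eta$. This identifies the tilt and proves (6.3).

**Step 4: an evolution variational inequality.** Let $g\in\mathcal D$. The function $z\cdot U'(z)$ is continuous and bounded below, so Fatou's lemma applies to it. The function $U'(z)$ is bounded in $L^{p'}(R_N)$, hence uniformly integrable. Moreover, $D(g_s)_N(x)-\widehat{\nabla g_s}(x/N)\to0$ uniformly. Therefore
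$$\begin{aligned}\liminf_N\int_0^{t_N}\mathcal A_N(s,g)\,ds&\ge\int_0^t\!\!\int_O\Big(\mu_{s,\theta}\big[(z-\widehat{\nabla g_s}(\theta))\cdot U'(z)\big]-1\Big)d\theta\,ds\\&\ge\int_0^t\big(J(h_s)-J(g_s)\big)ds.\end{aligned}$$
The second inequality uses (3.2) and (6.3). Inserting this and (6.2) into (5.2) gives
$$\begin{aligned}\limsup_N\tfrac12\|h_{t_N}^N-g_t\|^2\le{}&\tfrac12\|h_0-g_0\|^2\\&+\int_0^t\big[\langle v-\partial_sg,\,h-g\rangle+J(g)-J(h)\big]ds.\end{aligned}\tag{6.4}$$

**Step 5: conclusion.** Both sides of (6.4) are continuous functions of
$$g-f\in\mathcal W:=H^1(0,T;L^2)\cap L^p(0,T;\mathcal V).$$
The set $\mathcal D-f$ is dense in $\mathcal W$. Indeed, reflection and mollification in time reduce the claim to functions in $C^1([0,T];\mathcal V)$, and these are $C^1$-limits of polynomials with coefficients in $\mathcal K$. So (6.4) holds for all $g\in f+\mathcal W$.

Take any $g_0\in f+\mathcal V$, and let $g$ solve $v-\partial_sg\in\partial J(g)$ from $g_0$. By Section 4, $g\in f+\mathcal W$. The integrand in (6.4) is nonpositive, by the definition of the subdifferential. Also $\|g_t-S(v)_t\|\le\|g_0-h_0\|$. Hence
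$$\limsup_N\|h_{t_N}^N-S(v)_t\|\le2\|h_0-g_0\|.$$
Letting $g_0\to h_0$ gives the required contradiction. ∎

## 7. Proofs of Theorems A, B and C

**Proof of Theorem A.** For deterministic data, combine Proposition 9 for $v^N\equiv0$ with the moment bounds (5.4).

For random data, let $\Psi_N(\varphi_0)$ be the conditional expectation of $\sup_t\|h_t^N-S(0)_t\|^2$ given $\varphi_0$. It tends to zero along every deterministic sequence with $h_0^N\to h_0$, and so it tends to zero in probability. By (5.4), $\Psi_N\le C(1+\|h_0^N\|^2)$. This bound is uniformly integrable, so $\mathbb E\Psi_N\to0$. ∎

**Proof of Theorem B.** We use the weak convergence method of Budhiraja and Dupuis [BuD]. The forcing $v$ is determined by $S(v)$, so $I(S(v))=\frac14\int_0^T\|v\|^2$. By Lemma 6, the sublevel sets of $I$ are compact. By the equivalence of the Laplace and large deviation principles [DE, §1.2], it suffices to prove
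$$a_N:=-N^{-d}\log\mathbb Ee^{-N^d\Phi(h^N)}\to\inf(I+\Phi)$$
for every bounded Lipschitz $\Phi$ on $C([0,T];L^2)$.

The Boué–Dupuis formula [BoD] states that, for bounded measurable $\Psi$,
$$-\log\mathbb Ee^{-\Psi(B)}=\inf_\beta\mathbb E\Big[\tfrac12\int_0^T|\beta|^2+\Psi\Big(B+\int_0^\cdot\beta\Big)\Big],$$
where $\beta$ ranges over square-integrable progressively measurable processes. Taking $\beta=v/\sqrt2$ gives
$$a_N=\inf_v\mathbb E\Big[\tfrac14\int_0^T\|v\|^2+\Phi(h^{N,v})\Big],$$
where $h^{N,v}$ is the profile of (5.1) with control $v$.

For the upper bound, fix $v\in L^2(0,T;L^2)$ and use its cell averages on $O_N$ as the control. Proposition 9 and Lemma 6 give $\limsup a_N\le I(S(v))+\Phi(S(v))$.

For the lower bound, choose controls within $1/N$ of the infimum. Their expected cost is at most $2\|\Phi\|_\infty+1$. Switch each control off when $\int\|v\|^2$ reaches $m$, and call the result $v^N$. This lowers the cost and changes the path with probability at most $C/m$. By Proposition 9,
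$$a_N\ge\mathbb E\Big[\tfrac14\int_0^T\|v^N\|^2+\Phi(S(v^N))\Big]-\frac Cm-o(1)\ge\inf(I+\Phi)-\frac Cm-o(1).$$
Let $N\to\infty$ and then $m\to\infty$. ∎

**Proof of Theorem C.** We run Sections 5 and 6 with $v^N\equiv0$, replacing $L^2$ by the space $\dot H^{-1}$ of mean-zero distributions. Take $\mathcal V=W^{1,p}\cap\dot H^{-1}$. Let $\mathcal K$ consist of the mean-zero trigonometric polynomials with rational coefficients; it is dense in $\mathcal V$ by Fejér summation. The functional $J$ is convex, lower semicontinuous and densely defined on $\dot H^{-1}$, so Brezis's theorem defines the limit flow.

On mean-zero step functions, put $\langle k,k'\rangle_N=\langle k,\mathsf L_N^{-1}k'\rangle$. We use three facts.

* The spectrum of $\mathsf L_N$ on these functions lies in $[1,4dN^2]$. So $\|k\|_N\le\|k\|\le CN\|k\|_N$.
* We have $\|k\|_{\dot H^{-1}}\le\|k\|_N$. Indeed, $\langle k,w\rangle=\langle k,w^N\rangle$ for $w\in H^1$, and $\langle w^N,\mathsf L_Nw^N\rangle\le\|\nabla w\|^2$ by Jensen's inequality.
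* For $k\in\mathcal K$, $\mathsf L_N^{-1}k^N\to(-\Delta)^{-1}k$ uniformly, as one checks on each Fourier mode. With the first fact and approximation in $L^2$, this gives $\|h_0^N-g_0^N\|_N\to\|h_0-g_0\|_{\dot H^{-1}}$.

Itô's formula for (1.3) is (5.2) with the inner product $\langle\cdot,\cdot\rangle_N$, and with $|O_N|$ replaced by $N^d-1$ in $\mathcal A_N$. The quadratic variation has the same form in the new norm. Hence Lemma 7 holds in that norm.

In Step 1 of Lemma 8, the bounds on the heights, the drift and the Gaussian covariance change only by fixed powers of $N$. Taking $\varepsilon$ to be a sufficiently large power of $1/N$ again gives entropy $O(N^d\log N)$. In Step 2, the Dirichlet form becomes $N^2\pi[\partial k\cdot\mathsf L_N\partial k]\ge N^2\pi[|\partial k|^2]$. So Lemma 8 also holds.

In Proposition 9, the discrete Poincaré inequality bounds $h^N$ in $L^p([0,T]\times\mathbb T^d)$, and we take the weak limit $h$ there. By the second fact, $h\in L^\infty(0,T;\dot H^{-1})$, so $h\in L^p(0,T;\mathcal V)$. The third fact gives (6.2), with $\langle\cdot,\cdot\rangle_N$ on the left and the $\dot H^{-1}$ inner product on the right. Step 3 and the lower bound on $\mathcal A_N$ are unchanged. The second fact then gives (6.4) in $\dot H^{-1}$, and Step 5 completes the proof. ∎
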